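\documentclass[12pt, onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{corollary}{\bf Corollary}
\newtheorem{lemma}{\bf Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{Achieving Half the Random-Coding Exponent with Polynomial-Complexity Concatenated Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that half the random-coding error exponent can be approached with worst-case polynomial encoding and decoding complexity, over every discrete memoryless channel and at every rate below capacity. Near capacity this is twice the Blokh-Zyablov exponent. A multi-level version of the scheme strictly exceeds the Blokh-Zyablov exponent of random inner codes at every rate. Corresponding exponents are derived for fountain communication. The results rest on a soft list decoder for subcodes of algebraic-geometry codes that can use as many as $q^{1/2-o(1)}$ candidates for a $q$-ary symbol.
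\end{abstract}

\section{Introduction}\label{SectionI}
Over a discrete memoryless channel, the error probability of a good code of rate $R$ decreases exponentially in the number of received symbols. Random codes achieve an exponent $E_r(R)$ \cite{Gallager65}, which is optimal between the critical rate and the capacity \cite{SGB67}. They achieve the same exponent in fountain communication, where the receiver observes an arbitrary subset of an infinite transmitted sequence \cite{Shamai07}. Decoding a random code by exhaustive search takes exponential time. A basic question in both models is how much of $E_r(R)$ can be kept when the encoder and the decoder must be efficient.

Forney \cite{Forney66} obtained a positive exponent with polynomial complexity by code concatenation, and Blokh and Zyablov \cite{Blokh82} improved it with multi-level concatenation. Later work lowered the complexity of reaching these exponents \cite{Barg05}\cite{Guruswami05}\cite{Wang09a}. Wang and Luo \cite{Wang09b} carried the linear-complexity schemes over to fountain communication, with somewhat smaller exponents. To our knowledge, the Blokh-Zyablov exponent of 1982 is still the best published exponent for polynomial-time decoding over a general channel. Near capacity it is a quarter of $E_r(R)$, and Forney's exponent is a vanishing fraction of $E_r(R)$. The loss is due to the decoder, since Thommesen \cite{Thommesen87} showed that concatenated codes attain $E_r(R)$ under maximum likelihood decoding. An inner decoder that fails has usually narrowed a $q$-ary outer symbol down to $q^{\alpha}$ candidates, with $\alpha$ small. The classical outer decoders cannot use this information.

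List decoders can accept several candidates per symbol \cite{GS99}\cite{Koetter03}, and have been combined with multi-level concatenation against adversarial errors \cite{GR09}. Recently, Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26} list decoded Reed-Solomon codes over prime fields up to capacity by interpolating with ``hidden derivatives" of the message polynomial. They credit the first-order case to a submission by the user nasqret to the Proximity Prize. The method was developed further by Jeronimo \cite{Jeronimo26}, and Wu and Yang \cite{Wu26} used it to bound list recovery with large input lists. Its cost is exponential in the number of derivatives, and lists of size $q^{\alpha}$ call for $q^{\Omega(1)}$ derivatives. For a Reed-Solomon code, where $q$ is at least the code length, this cost is not polynomial.

In this paper, we show that the exponent $E_r(R)/2$ can be approached with polynomial complexity over every discrete memoryless channel and at every rate below capacity. Above the critical rate, efficient coding therefore costs asymptotically at most a factor of two in codeword length. We also show that multi-level codes strictly exceed the Blokh-Zyablov exponent of random inner codes at every rate, and that in fountain communication they strictly exceed the concatenated coding exponents of \cite{Wang09b}. To keep $q$ constant, we apply the interpolation of \cite{BCPZZ26} to algebraic-geometry codes, with multiplicities determined by the likelihood ranks of the symbols. This produces a nonlinear differential equation in a characteristic smaller than its degree, where the solver of \cite{Kopparty15} does not apply. We prove a uniform bound on the branching of its power series solutions, and remove the remaining ambiguity with a pre-code in the spirit of \cite{GX12}. We do not reach the full exponent $E_r(R)$, and the complexity is not linear.

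Section \ref{SectionII} describes the two communication models. Section \ref{SectionIII} presents the outer codes. The concatenated codes and their exponents are given in Section \ref{SectionIV}, and Section \ref{SectionV} concludes. Proofs are collected in the Appendix. All logarithms are natural.

\section{Block and Fountain Communication Models}\label{SectionII}
Consider a memoryless channel $p_{Y|X}$ with finite alphabets and capacity $\mathcal C>0$, known at both ends. The encoder and the decoder share a random variable $\theta$ that selects the codebook. The encoder maps a message $w\in\{1,\cdots,W\}$ to a sequence of channel inputs. The decoder observes the outputs at the times in a schedule $\mathcal N$ with $|\mathcal N|=N$, and reports an estimate $\hat w$. The rate is $(\log W)/N$.

In the {\it block model}, $\mathcal N=\{1,\cdots,N\}$. In the {\it fountain model} \cite{Shamai07}\cite{Wang09b}, $\mathcal N$ is an arbitrary set of positive integers, chosen independently of $\theta$ and known to the decoder but not to the encoder. A decoder that receives more than $N$ symbols uses the first $N$. The error probability is
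\begin{equation}
P_e(N)=\max_w\sup_{\mathcal N}Pr\{\hat w\ne w\,|\,w,\mathcal N\}.
\end{equation}

We say that an exponent $E$ can be {\it approached with polynomial complexity} at rate $R$ if, for every $\epsilon>0$ and all large $N$, there is a scheme of rate at least $R$ with $P_e(N)\le e^{-N(E-\epsilon)}$ whose construction, encoding and decoding take worst-case time $O(N^c)$. Here $c$ is an absolute constant, while the implied factor may depend on the channel, $R$ and $\epsilon$. A fountain encoder spends, in addition, a constant number of operations per transmitted symbol.\footnote{Multiplying or comparing likelihoods counts as an operation. For rational transition probabilities the bit complexity is also polynomial.} In the block model shared randomness can be dispensed with. By Markov's inequality, a value of $\theta$ drawn once gives, with probability at least $1-e^{-\epsilon N}$, a deterministic code with average error probability at most $e^{-N(E-2\epsilon)}$.

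For an input distribution $p_X$ with mutual information $I(p_X)$, let
\begin{eqnarray}
&& E_0(\rho,p_X)=-\log\sum_y\Big(\sum_x p_X(x)p_{Y|X}(y|x)^{\frac1{1+\rho}}\Big)^{1+\rho},\nonumber\\
&& E_r(R)=\max_{p_X,\,0\le\rho\le1}\{E_0(\rho,p_X)-\rho R\}.
\end{eqnarray}
If $I(p_X)>0$, then $E_0$ is concave in $\rho\ge0$ with a strictly positive derivative, and at $\rho=0$ it has value $0$ and derivative $I(p_X)$ \cite[Theorem 5.6.3]{Gallager68}.

\section{Outer Codes with Soft List Decoding}\label{SectionIII}
A {\it ranking} of $\F_q$ is a bijection $G:\F_q\to\{1,\cdots,q\}$, where rank $1$ marks the most plausible symbol. The outer decoder receives one ranking for each position.

\begin{theorem}\label{Theorem1}
For every $\zeta>0$ there is a $p_0$ with the following property. Let $p\ge p_0$ be prime, $q=p^2$, $0<\lambda_0<1-\zeta$ and $K>0$. For all large $n$ there is a code in $\F_q^n$, specified by a random seed, such that:
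\begin{enumerate}
\item For every seed, the code has minimum distance at least $\lambda_0n+1$. It encodes a fixed number, at least $(1-\lambda_0-\zeta)n$, of $q$-ary symbols.
\item Except for a set of seeds of probability at most $e^{-Kn}$, the following holds for all rankings $G_1,\cdots,G_n$. The decoder outputs a list of $O(n)$ codewords, with their messages, that contains every codeword $(c_1,\cdots,c_n)$ satisfying
\begin{equation}\label{Radius}
\sum_{k=1}^n\min\left\{1,\frac{2\log G_k(c_k)}{\log q}\right\}\le\lambda_0n.
\end{equation}
\item Construction, encoding and decoding take time $O(n^c)$ for every seed, with $c$ an absolute constant. Implied factors depend on $p$ and $K$.
\end{enumerate}
\end{theorem}

Appendix \ref{ProofTheorem1} contains the proof.

In (\ref{Radius}), a position whose correct symbol has rank $q^{\alpha}$ consumes only $\min\{1,2\alpha\}$ redundant symbols. The factor $2$ has a simple source. With $d$ derivatives, a symbol of rank $r\le d$ consumes about $\log r/\log d$ redundant symbols. On a curve of genus $g$ we can afford about $n/g$ derivatives, and the best asymptotic value of $n/g$ is $\sqrt q-1$ \cite{TVZ82}\cite{DV83}.

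\section{Concatenated Codes}\label{SectionIV}
An $m$-level code is specified by an input distribution $p_X$, level rates $w_1,\cdots,w_m>0$, and outer redundancies $\lambda_1,\cdots,\lambda_m\in(0,1)$. Write $b_j=w_1+\cdots+w_j$. Let $N=N_oN_i$, where $N_i$ is a large constant and $N_o$ tends to infinity. Other values of $N$ are handled by ignoring fewer than $N_i$ received symbols. By Bertrand's postulate, we can choose squares of primes $q_j$ with
\begin{equation}\label{FieldSize}
e^{N_iw_j}\le q_j\le4e^{N_iw_j}.
\end{equation}

The encoder splits the message into $m$ parts. It encodes the $j^{th}$ part with the code of Theorem \ref{Theorem1} over $\F_{q_j}$, with $n=N_o$ and $\lambda_0=\lambda_j$. The $k^{th}$ symbols of the $m$ outer codewords form an index $\xi_k\in\Xi=\F_{q_1}\times\cdots\times\F_{q_m}$. For each time $l$ there is a table $(x_l(v))_{v\in\Xi}$ of channel inputs, all entries being i.i.d. with distribution $p_X$. A switch selects $Z_l\in\{1,\cdots,N_o\}$, and the encoder sends $x_l(\xi_{Z_l})$. In the block model the switch is cyclic. In the fountain model the $Z_l$ are i.i.d. uniform, as in \cite{Wang09b}. The seeds, the tables and the switch are independent and make up $\theta$.

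The decoder first computes the inner likelihoods
\begin{equation}
L_k(v)=\prod_{l\in\mathcal N:\,Z_l=k}p_{Y|X}(y_l|x_l(v)),\qquad v\in\Xi.
\end{equation}
It then decides the levels in the order $j=m,\cdots,1$. At level $j$, the score $\Lambda_k(a)$ of $a\in\F_{q_j}$ is the maximum of $L_k(v)$ over the indices $v$ whose $j^{th}$ component is $a$ and whose higher components agree with the decisions already made. The decoder ranks the symbols at each position by decreasing score, breaking ties in a fixed order, and runs the decoder of Theorem \ref{Theorem1}. From the list it selects a codeword maximizing $\prod_k\Lambda_k(c_k)$. An empty list counts as an error.

To treat the two models together, define for $0\le\lambda\le1$
\begin{equation}\label{Phi}
\Phi(\lambda,\rho)=\left\{\begin{array}{ll}\lambda E_0(\rho,p_X)&\mbox{in the block model},\\ -\log\left(1-\lambda+\lambda e^{-E_0(\rho,p_X)}\right)&\mbox{in the fountain model}.\end{array}\right.
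\end{equation}

\begin{theorem}\label{Theorem2}
At any rate $R<\sum_jw_j(1-\lambda_j)$, the $m$-level codes approach the following exponent with polynomial complexity,
\begin{equation}\label{General}
E=\min_{1\le j\le m}\ \min_{\lambda_j\le\lambda\le1}\ \max_{0\le\rho\le1}\left\{\Phi(\lambda,\rho)-\rho\left(\lambda b_j-\frac{\lambda_jw_j}2\right)\right\}.
\end{equation}
\end{theorem}

Theorem \ref{Theorem2} is proved in Appendix \ref{ProofTheorem2}. Here $\lambda$ is the fraction of inner codes involved in an error event, and the term $\lambda_jw_j/2$ is the gain from soft decoding. Our main result follows by choosing the inner rate of a one-level code so that the worst fraction is $1/2$.

\begin{theorem}\label{Theorem3}
For every discrete memoryless channel and every $0<R<\mathcal C$, one-level concatenated codes approach, with polynomial complexity, the exponent
\begin{equation}\label{Half}
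E_h(R)=\frac12E_r(R)
\end{equation}
in the block model, and the exponent
\begin{equation}\label{FountainHalf}
E_{Fh}(R)=\max_{p_X,\,0\le\rho\le1}\left\{\log\frac2{1+e^{-E_0(\rho,p_X)}}-\frac{\rho R}2\right\}
\end{equation}
in the fountain model.
\end{theorem}

The proof appears in Appendix \ref{ProofTheorem3}.

At low rates the Blokh-Zyablov exponent can exceed (\ref{Half}), and more levels are useful. Let $F(\rho)=E_0(\rho,p_X)$ in the block model and $F(\rho)=1-e^{-E_0(\rho,p_X)}$ in the fountain model. Define
\begin{eqnarray}
&&E_L(x,p_X)=\max_{0\le\rho\le1}\{F(\rho)-\rho x\},\nonumber\\
&&E_{BZ}(R)=\sup_{p_X,\,R<b<I(p_X)}(b-R)\left[\int_0^b\frac{dx}{E_L(x,p_X)}\right]^{-1}.\label{BZ}
\end{eqnarray}
In the block model, this is the Blokh-Zyablov exponent of random inner codes. In the fountain model, it is at least as large as each concatenated coding exponent of \cite{Wang09b}. Indeed, the limiting multi-level exponent $E_{Fc}^{(\infty)}(R)$ of that paper is (\ref{BZ}) with $F$ replaced by $E_0(1-E_0)$. Its one-level exponent is at most the supremum of $(1-R/b)E_L(b,p_X)$ with $F$ replaced by $E_0-E_0^2/2$. Both replacements are at most $1-e^{-E_0}$, and $E_L$ is decreasing in $x$.

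\begin{theorem}\label{Theorem4}
In both models, for every discrete memoryless channel and every $0<R<\mathcal C$, concatenated codes with finitely many levels approach an exponent strictly greater than $E_{BZ}(R)$ with polynomial complexity.
\end{theorem}

Appendix \ref{ProofTheorem4} gives the proof. The size of the improvement near capacity is as follows.

\begin{corollary}\label{Corollary1}
Fix $p_X$ in all of the above exponents. Suppose that $I=I(p_X)>0$ and $V=-\frac{\partial^2E_0}{\partial\rho^2}(0,p_X)>0$. As $R$ increases to $I$, in the block model,
\begin{equation}
E_h(R)\sim\frac{(I-R)^2}{4V},\qquad E_{BZ}(R)\sim\frac{(I-R)^2}{8V},
\end{equation}
and in the fountain model,
\begin{equation}
E_{Fh}(R)\sim\frac{(I-R)^2}{4V+2I^2},\qquad E_{Fc}^{(\infty)}(R)\sim\frac{(I-R)^2}{8V+16I^2}.
\end{equation}
\end{corollary}

Corollary \ref{Corollary1} is proved in Appendix \ref{ProofCorollary1}.

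For a binary symmetric channel with crossover probability $0.1$, we have $I\approx0.368$ and $V\approx0.435$. Near capacity, $E_{Fh}$ is then about $2.8$ times the multi-level exponent of \cite{Wang09b}, and about $1.7$ times the Blokh-Zyablov exponent of the block model.

In the block model, the Blokh-Zyablov exponent can be raised by expurgating the inner codes. Theorem \ref{Theorem4} makes no claim about that version. Expurgation changes the integral in (\ref{BZ}) only below the critical rate, so the factor of two in Corollary \ref{Corollary1} holds against it as well.

\section{Conclusions}\label{SectionV}
Concatenated codes with softly decoded algebraic-geometry outer codes approach half the random-coding exponent of every discrete memoryless channel in polynomial time. They improve on the Blokh-Zyablov exponent of random inner codes, and on its fountain counterparts, at every rate. The degree of the polynomial is absolute, but the constant factors are far too large for practical use. If the factor $2$ could be removed from (\ref{Radius}), the proofs of Theorems \ref{Theorem2} and \ref{Theorem3} would give the full exponent $E_r(R)$ in the block model. Whether that exponent can be reached in polynomial time, and whether $E_r(R)/2$ can be reached in linear time, are not settled here.

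\appendix
\subsection{Proof of Theorem \ref{Theorem1}}\label{ProofTheorem1}
\begin{IEEEproof}
The proof has four parts. Part I sets up the curve and a derivation on it. Part II finds one differential equation satisfied by all functions that meet (\ref{Radius}). Part III shows that the power series solutions of such an equation branch slowly. Part IV defines the code and searches the tree of solutions.

Throughout, $p$ is large in terms of $\zeta$, and $n$ is large in terms of $p$. Put
\begin{equation}
\ell=\log p,\qquad d=\lfloor p/\ell\rfloor,\qquad M=d^2,\qquad\kappa=\lfloor(1-\lambda_0-\zeta/2)n\rfloor.
\end{equation}
The harmonic number $H_d=\sum_{j=1}^d1/j$ satisfies $H_d+2\le\ell$. Write $\mathcal O=\F_q[[t]]$, let $D$ be differentiation with respect to $t$, and let $\ord$ be the order of vanishing at $t=0$.

{\bf Part I: }
For a prime $u\ne p$, the modular curve $X_0(u)$ over $\F_{p^2}$ has genus $g\le(u+1)/12$ and at least $(p-1)(u+1)/12$ rational points \cite{TVZ82}. Choose $u$ with $2n/p\le(u+1)/12\le5n/p$, so that $g\le5n/p$. Fix a rational point $P_\infty$. Let $\mathcal L(a)$ be the space of functions with a pole of order at most $a$ at $P_\infty$ and no other pole. By the Riemann-Roch theorem, $\dim\mathcal L(a)\ge a-g+1$. A nonzero member of $\mathcal L(a)$ has at most $a$ zeros, counted with multiplicity.

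Let $\omega_0$ be a nonzero differential. The divisor $(3g-2)P_\infty-\operatorname{div}\omega_0$ has degree $g$, so its Riemann-Roch space contains a function $z\ne0$. Then $\omega=\omega_0/z$ has divisor $(3g-2)P_\infty-A$, with $A$ effective of degree $g$. Define the derivation $\partial f=\mathrm df/\omega$. Since $\omega$ has no zero outside $P_\infty$,
\begin{equation}\label{PoleGrowth}
\partial\mathcal L(a)\subseteq\mathcal L(a+3g).
\end{equation}
At least $(p-2)(u+1)/12-1\ge n$ rational points differ from $P_\infty$ and lie outside $A$. Fix $n$ of them, $P_1,\cdots,P_n$, and a local parameter $t$ at each.

At $P_k$ we have $D=\eta\partial$ for a unit $\eta$ of $\mathcal O$. Hence $(D,\cdots,D^d)$ is obtained from $(\partial,\cdots,\partial^d)$ by an invertible triangular matrix over $\mathcal O$. Because $d<p$, Taylor's formula gives $f(0)\equiv\sum_{j=0}^d(-t)^jD^jf/j!\pmod{t^{d+1}}$ for every $f\in\mathcal O$. Consequently there are series $\tau_{kj}\in t^j\mathcal O$ such that every function $f$ regular at $P_k$ satisfies
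\begin{equation}\label{Taylor}
f\equiv f(P_k)+\sum_{j=1}^d\tau_{kj}\,\partial^jf\pmod{t^{d+1}}.
\end{equation}

The algorithms below use the curve only through the expansions, to $O(n)$ terms at the points $P_k$, of $\omega$ and of bases of $\mathcal L(\kappa)$ and $\mathcal L(Mn)$. These tables are computed once. This takes polynomial time, since the modular polynomial gives a plane model of degree $O(u)$, and rational points, Riemann-Roch spaces and local expansions are computable in polynomial time from such a model; see \cite{KTV84}\cite{Hess02}.

{\bf Part II: }
This part adapts the interpolation of \cite{BCPZZ26}. We look for a nonzero polynomial $Q(Y_0,\cdots,Y_d)$ with coefficients in $\mathcal L(Mn)$, using only the monomials $\prod_jY_j^{e_j}$ with
\begin{equation}\label{Monomials}
e_0<M,\qquad\sum_{j=1}^dje_j\le dM,\qquad\sum_{j=1}^de_j\le(H_d+1)M.
\end{equation}
In particular, $\deg Q\le M\ell$.

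We first count the unknowns. The simplex $\{x\in\mathbb R_{\ge0}^d:\sum_jjx_j\le dM\}$ has volume $\Omega=(dM)^d/(d!)^2$. For a uniform point of it, $x_j$ has mean $dM/(j(d+1))\le M/j$. By Markov's inequality, the part where $\sum_jx_j\le(H_d+1)M$ has volume at least $\Omega/(H_d+1)\ge\Omega/\ell$. Rounding down maps this part to vectors $(e_1,\cdots,e_d)$ allowed by (\ref{Monomials}), so there are at least $\Omega/\ell$ such vectors. Since $\dim\mathcal L(Mn)\ge Mn/2$, the number of unknowns over $\F_q$ is at least
\begin{equation}\label{Unknowns}
\frac{nM^2\Omega}{2\ell}.
\end{equation}

Assign to rank $r$ the integer
\begin{equation}
\mu(r)=\max\left\{0,\left\lfloor\log\frac d{r\ell^5}\right\rfloor\right\}.
\end{equation}
For each $k$ and each $a\in\F_q$ with $\mu=\mu(G_k(a))\ge1$, expand the coefficients of $Q$ at $P_k$ and require that
\begin{equation}\label{Constraint}
Q\Big(a+\sum_{j=1}^d\tau_{kj}Y_j+t^{d+1}Z,\ Y_1,\cdots,Y_d\Big)\equiv0\pmod{t^{\mu M}}
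\end{equation}
in $\mathcal O[Z,Y_1,\cdots,Y_d]$. This is one homogeneous linear equation for each monomial $t^iZ^e\prod_{j\ge1}Y_j^{e_j}$ with $i<\mu M$ that can occur.

In the first argument of $Q$, each $Y_j$ comes with a factor $t^j$, and $Z$ comes with $t^{d+1}$. An occurring monomial therefore has $(d+1)e\le i$ and $\sum_jje_j\le dM+i$. There are $\mu M$ choices of $i$, and at most $\mu d=\mu M/d$ choices of $e$. By attaching a unit cube to each lattice point, the number of choices of $(e_1,\cdots,e_d)$ is at most
\begin{equation}
\frac{\left(dM+\mu M+d(d+1)/2\right)^d}{(d!)^2}\le\Omega\left(1+\frac{\mu+1}d\right)^d\le\Omega\exp(\mu+1).
\end{equation}
If $\mu(r)\ge1$, then $r\le d$, $\mu(r)\le\ell$ and $\exp(\mu(r))\le d/(r\ell^5)$. The total number of equations is thus at most
\begin{equation}
n\sum_{r:\,\mu(r)\ge1}\frac{\mu(r)^2M^2\Omega\exp(\mu(r)+1)}d\le nM^2\Omega\sum_{r=1}^d\frac3{r\ell^3}\le\frac{3nM^2\Omega}{\ell^2}.
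\end{equation}
This is less than (\ref{Unknowns}) when $\ell>6$. A nonzero $Q$ exists, and the decoder finds one by deterministic Gaussian elimination on a system of size $O(n)$.

Now let $f\in\mathcal L(\kappa)$ have values $c_k=f(P_k)$ satisfying (\ref{Radius}), and consider the function $Q(f,\partial f,\cdots,\partial^df)$. By (\ref{PoleGrowth}) and (\ref{Monomials}), its only pole has order at most
\begin{equation}\label{Poles}
Mn+\kappa M\ell+3gdM\le M(\kappa\ell+2n),
\end{equation}
where we used $3gd\le15n/\ell\le n$. By (\ref{Taylor}) and (\ref{Constraint}), it vanishes at $P_k$ to order at least $M\mu(G_k(c_k))$. For large $p$ and every $r$,
\begin{equation}
\mu(r)\ge\max\{0,\ell-\log r\}-7\log\ell=\ell\left(1-\min\left\{1,\frac{2\log r}{\log q}\right\}\right)-7\log\ell.
\end{equation}
The number of zeros is therefore at least $Mn((1-\lambda_0)\ell-7\log\ell)$. This exceeds (\ref{Poles}) once $\zeta\ell/2>7\log\ell+2$. Hence
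\begin{equation}\label{ODE}
Q(f,\partial f,\cdots,\partial^df)=0.
\end{equation}

{\bf Part III: }
For $U\in\mathcal O[Y_0,\cdots,Y_d]$ and $h\in\mathcal O$, write $U[h]=U(h,Dh,\cdots,D^dh)$ and $\mathcal Z(U)=\{h:U[h]=0\}$. Let $\mathcal Q$ be the set of such polynomials that have degree at most $M\ell$ and at least one unit coefficient. Both $\mathcal O$ and $\mathcal Q$ are compact in the $t$-adic topology, and $U[h]$ is continuous in $(U,h)$.

Let $U\ne0$ have degree at most $M\ell$, let $i$ be a multiple of $p$, and let $\varphi\in\mathcal O$. Substitute $D^j\varphi+t^iY_j$ for each $Y_j$ in $U$, and divide by the largest possible power of $t$. Call the result $U_{\varphi,i}\in\mathcal Q$. Since $Dt^i=0$,
\begin{equation}\label{Rescale}
\varphi+t^ih\in\mathcal Z(U)\quad\Longleftrightarrow\quad h\in\mathcal Z(U_{\varphi,i}).
\end{equation}

\begin{lemma}\label{Lemma1}
There are positive integers $s$ and $s'$, depending only on $p$, such that for every $U\in\mathcal Q$ the set
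\begin{equation}
\mathcal B(U)=\{h\bmod t^{ps}:\ h\in\mathcal O,\ U[h]\equiv0\ (\mathrm{mod}\ t^{s'})\}
\end{equation}
has at most $q^{(d+2)s}$ elements.
\end{lemma}

We prove the lemma in three steps. The second is modeled on Furstenberg's treatment of compact families of sets that are closed under magnification \cite{Furstenberg08}. Call a residue class modulo $t^{ps}$ a {\it ball of depth} $s$, and give it weight $q^{-(d+1)s}$.

{\it Step 1: Each $\mathcal Z(U)$ has a finite cover by balls of positive depth and total weight at most $1$.}
If a nonconstant polynomial has all its partial derivatives in $Y_0,\cdots,Y_d$ equal to zero, it can be written as $\sum_{i=0}^{p-1}t^iU_i^p$ with $U_i\in\mathcal O[Y_0,\cdots,Y_d]$. At any of its zeros $h$, every $U_i[h]$ vanishes, because nonzero terms $t^iU_i[h]^p$ have distinct orders modulo $p$. Starting from $U$, repeatedly take nonzero partial derivatives and, in the case just described, nonzero components $U_i$. Both operations lower the degree, so this generates a finite set of nonzero polynomials, in which we include $U$.

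Given $h\in\mathcal Z(U)$, choose $U'$ of least degree in this set with $U'[h]=0$. It is nonconstant. By minimality it has a nonzero partial derivative, and that derivative does not vanish at $h$. So the series $a_j=(\partial U'/\partial Y_j)[h]$ are not all zero. Let $\nu=\min_j(\ord a_j-j)\ge-d$, and let $\alpha_j$ be the coefficient of $t^{\nu+j}$ in $a_j$. The polynomial
\begin{equation}
\chi(X)=\sum_{j=0}^d\alpha_jX(X-1)\cdots(X-j+1)
\end{equation}
is nonzero and has degree at most $d$. Its set $J$ of roots in $\F_p$ has at most $d$ elements.

Suppose that also $U'[\tilde h]=0$, and that $\tilde h-h$ has leading term $\beta t^i$ with $i>\nu+2d$. Expanding $U'$ about $h$ gives
\begin{equation}
0=\sum_{j=0}^da_jD^j(\tilde h-h)+O(t^{2(i-d)})=\beta\chi(i)t^{i+\nu}+O(t^{i+\nu+1}).
\end{equation}
Therefore $i\bmod p\in J$.

Partition $\mathcal Z(U)$ into countably many classes according to the triple $(U',\nu,J)$. Two members of one class first differ at an index $i$ with $i\le\nu+2d$ or $i\bmod p\in J$. So the class meets at most $q^{\nu+2d+1+ds}$ balls of depth $s$, and their total weight is at most $q^{\nu+2d+1-s}$. Taking $s$ large enough for each class gives a cover of total weight at most $1$. The set $\mathcal Z(U)$ is compact and balls are open, so a finite subcover exists.

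{\it Step 2: A uniform bound for exact solutions.}
Outside the cover from Step 1, $U[h]$ is a nonvanishing continuous function on a compact set. Hence $\ord U[h]<i$ there, for some $i$. The same cover then works for every polynomial congruent to $U$ modulo $t^i$. By compactness of $\mathcal Q$, finitely many covers serve all of $\mathcal Q$. Let $s_0\ge1$ bound the depths occurring in them.

We claim that, for all $U\in\mathcal Q$ and $s\ge0$, the set $\mathcal Z(U)$ meets at most $q^{ps_0+(d+1)s}$ balls of depth $s$. This is trivial for $s\le s_0$. For $s>s_0$, let the cover of $\mathcal Z(U)$ consist of balls of depths $s_1,s_2,\cdots$. By (\ref{Rescale}) and induction on $s$, the part of $\mathcal Z(U)$ in the $i^{th}$ ball meets at most $q^{ps_0+(d+1)(s-s_i)}$ balls of depth $s$. Summing over $i$ proves the claim, since the weights add up to at most $1$. Now fix $s=ps_0$, for which the bound is $q^{(d+2)s}$.

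{\it Step 3: Approximate solutions.}
Suppose that no $s'$ works with this $s$. Then for every $s'$ there are a $U\in\mathcal Q$ and $q^{(d+2)s}+1$ series, distinct modulo $t^{ps}$, on which $U$ vanishes modulo $t^{s'}$. Along a subsequence, the polynomials and all of the series converge. The limits are exact solutions that are still distinct modulo $t^{ps}$, contrary to Step 2. This proves Lemma \ref{Lemma1}.

The condition $U[h]\equiv0\pmod{t^{s'}}$ involves only $U\bmod t^{s'}$ and $h\bmod t^{s'+d}$. So a valid pair $(s,s')$, and a table of all the sets $\mathcal B(U)$, can be found by a finite search that does not depend on $n$.

{\bf Part IV: }
Let $T=\lfloor(\kappa-2g+1)/(ps)\rfloor$. By the Riemann-Roch theorem, the map sending $f\in\mathcal L(\kappa)$ to the first $Tps$ coefficients of its expansion at $P_1$ is onto. Fix a linear right inverse $\sigma$. We identify strings of coefficients with polynomials in $t$.

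Let $B=\lceil(K+\log q!)n\rceil$. The seed specifies a hash function $\Psi$ from $q$-ary strings of length at most $n$ to $\F_q^{(d+3)s}$, whose values at any $B$ distinct strings are independent and uniform. For example, embed the strings in $\F_{q^{n+1}}$, evaluate a random polynomial of degree less than $B$, and keep $(d+3)s$ coordinates.

The encoder builds a string $\varphi$ of $T$ windows, each of length $ps$. A window consists of $(p-d-3)s$ message symbols followed by $(d+3)s$ check symbols. The check symbols are the value of $\Psi$ on the entire string preceding them. The codeword is $(f(P_1),\cdots,f(P_n))$ with $f=\sigma(\varphi)$. Distinct messages give codewords at distance at least $n-\kappa\ge\lambda_0n+1$. The number of message symbols is at least
\begin{equation}
(\kappa-2g-ps)\left(1-\frac{d+3}p\right)\ge(1-\lambda_0-\zeta)n.
\end{equation}
This proves the first assertion.

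The decoder computes $Q$ as in Part II. Expanding at $P_1$ and rewriting the $\partial^j$ in terms of the $D^j$ turns (\ref{ODE}) into an equation $U[f]=0$, with $U\ne0$ of degree at most $M\ell$. Define a tree of depth $T$ as follows. The root is the empty string. The children of a string $\varphi$ of length $i$ are its extensions by the members of $\mathcal B(U_{\varphi,i})$. Each node has at most $\Delta=q^{(d+2)s}$ children. The tree depends on the rankings, but not on $\Psi$.

Call a node {\it valid} if all its check symbols are correct. The decoder explores the valid nodes from the root, and aborts with an empty list if it finds $B$ of them besides the root. Otherwise it outputs the messages and codewords of the valid nodes at depth $T$. Suppose that a codeword satisfies (\ref{Radius}). By (\ref{ODE}) and (\ref{Rescale}), each prefix of its string that consists of whole windows is a node, and this node is valid. So the codeword is listed unless the decoder aborts.

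If the decoder aborts, some rooted subtree with exactly $B$ non-root nodes is entirely valid. A subtree is determined by recording, in breadth-first order, which children of each of its nodes it contains. So there are at most $\binom{\Delta(B+1)}B\le(6\Delta)^B$ such subtrees. The last window of each non-root node prescribes one value of $\Psi$. If two of these nodes have the same argument of $\Psi$, they prescribe different values and cannot both be valid. Otherwise the $B$ conditions are independent. For fixed rankings, the probability of aborting is therefore at most
\begin{equation}
\left(6\Delta q^{-(d+3)s}\right)^B\le(6/q)^B\le\exp(-B).
\end{equation}
A union bound over the $(q!)^n$ tuples of rankings proves the second assertion.

It remains to bound the precision needed at a node. A nonzero coefficient of the top-degree part of $Q$ vanishes at $P_1$ to order at most $Mn$. An invertible linear change of variables over $\mathcal O$ preserves the least order among the coefficients of a homogeneous part, so the same bound holds for some top-degree coefficient of $U$. The substitution defining $U_{\varphi,i}$ multiplies that part by $t^{i\deg U}$. Hence the power of $t$ divided out is at most $Mn+iM\ell=O(n)$. Each of the $O(n)$ explored nodes thus requires a constant number of hash evaluations and of operations on series with $O(n)$ terms. This proves the third assertion.
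\end{IEEEproof}

\subsection{Proof of Theorem \ref{Theorem2}}\label{ProofTheorem2}
\begin{IEEEproof}
We may assume $E>0$. Choose $0<\zeta<\min_j(1-\lambda_j)$ with $\sum_jw_j(1-\lambda_j-\zeta)>R$. Take $N_i$ large enough for Theorem \ref{Theorem1} to apply at every level, and set $K=N_iE$. The rate and complexity claims follow from that theorem and (\ref{FieldSize}). Except with probability $me^{-NE}$, all $m$ seeds satisfy its second assertion. Fix such seeds, a message and a schedule.

We first record a form of Gallager's bound. It controls moments of ranks, as in Ar{\i}kan's analysis of guessing \cite{Arikan96}. Let $S\subseteq\{1,\cdots,N_o\}$ have size $\lambda N_o$. Let $\mathcal U$ be a fixed set of tuples $(v_k)_{k\in S}$ with $v_k\ne\xi_k$ for every $k\in S$. Let $\Gamma$ count the tuples in $\mathcal U$ with $\prod_{k\in S}L_k(v_k)\ge\prod_{k\in S}L_k(\xi_k)$. We claim that, for $\gamma>0$ and $0\le\rho\le1$,
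\begin{equation}\label{GallagerBound}
Pr\{\Gamma\ge\gamma\}\le(|\mathcal U|/\gamma)^\rho e^{-N\Phi(\lambda,\rho)}.
\end{equation}
This is trivial for $\rho=0$. For $\rho>0$, condition on the switch. Let $\mathbf x$ and $\mathbf y$ be the inputs and outputs at the $N_S$ observed times with $Z_l\in S$. For each tuple in $\mathcal U$, the corresponding input sequence is i.i.d. with distribution $p_X$ and independent of $(\mathbf x,\mathbf y)$. Bound each indicator in $\Gamma$ by the likelihood ratio raised to the power $1/(1+\rho)$. Jensen's inequality gives
\begin{equation}
\mathbb E[\Gamma^\rho|\mathbf x,\mathbf y]\le\left(|\mathcal U|\sum_{\mathbf x'}p_X(\mathbf x')\left[\frac{p_{Y|X}(\mathbf y|\mathbf x')}{p_{Y|X}(\mathbf y|\mathbf x)}\right]^{\frac1{1+\rho}}\right)^\rho.
\end{equation}
The average of the right hand side over $(\mathbf x,\mathbf y)$ is $|\mathcal U|^\rho e^{-N_SE_0(\rho,p_X)}$. In the block model $N_S=\lambda N$. In the fountain model $N_S$ is binomial with parameters $N$ and $\lambda$, whatever the schedule. In both cases $\mathbb E[e^{-N_SE_0}]=e^{-N\Phi(\lambda,\rho)}$, and Markov's inequality gives (\ref{GallagerBound}).

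By considering the first wrong decision, it suffices to bound the error probability at level $j$ when the correct higher levels are supplied. Let $(c_k)$ be the transmitted outer codeword of level $j$. At each position, $\Pi_j=q_1\cdots q_j\le4^me^{N_ib_j}$ indices have the correct higher components. Almost surely, $\Lambda_k(c_k)\ge L_k(\xi_k)>0$. An error can arise in two ways.

{\it The transmitted codeword is not listed.} Then (\ref{Radius}) fails. With $S=\{k:G_k(c_k)\ge2\}$, this implies
\begin{equation}
|S|>\lambda_jN_o,\qquad\prod_{k\in S}G_k(c_k)>q_j^{\lambda_jN_o/2}.
\end{equation}
For $k\in S$, at least $G_k(c_k)-1\ge G_k(c_k)/2$ indices $v\ne\xi_k$ have the correct higher components and satisfy $L_k(v)\ge L_k(\xi_k)$. Let $\mathcal U$ consist of all tuples on $S$ of wrong indices with correct higher components. Then $|\mathcal U|\le\Pi_j^{|S|}$, and $\Gamma\ge\gamma=2^{-N_o}q_j^{\lambda_jN_o/2}$.

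{\it Another codeword $(c_k')$ has at least as large a product of scores.} Let $S=\{k:c_k'\ne c_k\}$, so that again $|S|>\lambda_jN_o$. By the Singleton bound, at most $q_j^{|S|-\lambda_jN_o}$ codewords differ from $(c_k)$ exactly on $S$. Let $\mathcal U$ consist of the tuples on $S$ with correct higher components, $j^{th}$ components taken from one such codeword, and arbitrary lower components. Then $|\mathcal U|\le\Pi_j^{|S|}q_j^{-\lambda_jN_o}$. Cancelling the scores outside $S$ shows that $\Gamma\ge\gamma=1$.

In both cases, $\mathcal U$ is determined by $S$, we have $\lambda=|S|/N_o\ge\lambda_j$, and
\begin{equation}
\frac{|\mathcal U|}\gamma\le(2\cdot4^m)^{N_o}\exp\left(N\left(\lambda b_j-\frac{\lambda_jw_j}2\right)\right).
\end{equation}
Apply (\ref{GallagerBound}) to each fixed $S$ with the best $\rho$. Summing over the at most $2^{N_o}$ sets, the two cases and the $m$ levels gives
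\begin{equation}
P_e(N)\le3m\,4^{(m+1)N_o}e^{-NE}.
\end{equation}
The loss in the exponent tends to $(m+1)(\log4)/N_i$, which is less than $\epsilon$ for a large enough constant $N_i$.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{Theorem3}}\label{ProofTheorem3}
\begin{IEEEproof}
In their respective models, (\ref{Half}) and (\ref{FountainHalf}) both equal the maximum of $\Phi(1/2,\rho)-\rho R/2$ over $p_X$ and $\rho$. This maximum is positive for $R<\mathcal C$, because $\Phi(1/2,\rho)$ has slope $I(p_X)/2$ at $\rho=0$. Fix maximizers $p_X$ and $\rho>0$, and put
\begin{equation}
b=\frac1\rho\,\frac{\partial\Phi}{\partial\lambda}\left(\frac12,\rho\right).
\end{equation}
Since $\Phi$ is convex in $\lambda$,
\begin{equation}\label{Tangent}
\Phi(\lambda,\rho)-\rho b\lambda\ge\Phi(1/2,\rho)-\rho b/2,\qquad0\le\lambda\le1.
\end{equation}
At $\lambda=0$ this gives $\rho b/2\ge\Phi(1/2,\rho)>\rho R/2$, so $b>R$. Take $m=1$, $w_1=b$ and $\lambda_1=1-R/b$. By (\ref{Tangent}), for every $\lambda$,
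\begin{equation}
\Phi(\lambda,\rho)-\rho\left(\lambda b-\frac{b-R}2\right)\ge\Phi(1/2,\rho)-\frac{\rho R}2.
\end{equation}
By Theorem \ref{Theorem2}, the exponent claimed for $R$ is approached at every smaller rate. Both exponents are continuous in $R$. Applying the argument at rates slightly above $R$ completes the proof.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{Theorem4}}\label{ProofTheorem4}
\begin{IEEEproof}
In both models $\Phi(\lambda,\rho)\ge\lambda F(\rho)$. When $I(p_X)>0$, the function $F$ is concave, with $F(0)=0$, $F'(0)=I(p_X)$ and $F'(1)>0$. Hence $0<E_L(x,p_X)\le I(p_X)-x$ for $0\le x<I(p_X)$. The quotient in (\ref{BZ}) therefore tends to zero uniformly as $b$ approaches $R$ or $I(p_X)$. By continuity and compactness, the supremum is attained. Fix maximizers $p_X$ and $b$, and write $E_L(x)=E_L(x,p_X)$.

Choose $0<b_1<\min\{b,F'(1),2E_L(b)\}$. On $[0,b_1]$ we have $E_L(x)=F(1)-x$, so $1/E_L$ is strictly convex there, and
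\begin{equation}
\frac{b_1}{E_L(b_1/2)}<\int_0^{b_1}\frac{dx}{E_L(x)}.
\end{equation}
Extend $0=b_0<b_1$ to a partition $b_0<b_1<\cdots<b_m=b$, with widths $w_j$ and midpoints $x_j$. If the partition of $[b_1,b]$ is fine enough, then all $w_j\le2E_L(b)$, and $\Sigma=\sum_jw_j/E_L(x_j)$ is less than $\int_0^bdx/E_L(x)$. We can therefore choose $R'>R$ with $E^*=(b-R')/\Sigma>E_{BZ}(R)$.

Set $\lambda_j=E^*/E_L(x_j)$, so that $\sum_jw_j(1-\lambda_j)=R'$. The $\lambda_j$ increase with $j$. Discard the top levels with $\lambda_j\ge1$, if there are any. This does not lower the sum or change the remaining $b_j$.

Let $\rho_j$ attain $E_L(x_j)$. Then $F(\rho_j)-\rho_jb_j=E_L(x_j)-\rho_jw_j/2\ge0$. For $\lambda\ge\lambda_j$, it follows that
\begin{eqnarray}
\Phi(\lambda,\rho_j)-\rho_j\left(\lambda b_j-\frac{\lambda_jw_j}2\right)&\ge&\lambda\left(F(\rho_j)-\rho_jb_j\right)+\frac{\rho_j\lambda_jw_j}2\nonumber\\
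&\ge&\lambda_jE_L(x_j)=E^*.
\end{eqnarray}
By Theorem \ref{Theorem2}, the exponent $E^*$ is approached at rate $R$.
\end{IEEEproof}

\subsection{Proof of Corollary \ref{Corollary1}}\label{ProofCorollary1}
\begin{IEEEproof}
Let $\phi$ be continuous on $[0,1]$, with $\phi(\rho)<\rho I$ for $\rho>0$ and $\phi(\rho)=I\rho-v\rho^2/2+o(\rho^2)$ for some $v>0$. As $x$ increases to $I$, the maximizers of $\phi(\rho)-\rho x$ tend to zero, and so the maximum is asymptotic to $(I-x)^2/(2v)$. With $\phi$ in place of $F$, the integral in (\ref{BZ}) is then asymptotic to $2v/(I-b)$. Maximizing $(b-R)(I-b)/(2v)$ over $b$ shows that (\ref{BZ}) is asymptotic to $(I-R)^2/(8v)$.

Taking $\phi=E_0$, for which $v=V$, gives the two block expressions. For $2E_{Fh}$, take $\phi=2\log(2/(1+e^{-E_0}))=E_0-E_0^2/4+O(E_0^3)$, for which $v=V+I^2/2$. For $E_{Fc}^{(\infty)}$, take $\phi=E_0(1-E_0)$, for which $v=V+2I^2$. Each of these functions is at most $E_0$, which is less than $\rho I$ for $\rho>0$ because $V>0$.
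\end{IEEEproof}

\end{document}
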